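\documentclass[11pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{example}[thm]{Example}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Zset}{\mathbb{Z}}
\newcommand{\Qset}{\mathbb{Q}}
\newcommand{\Rset}{\mathbb{R}}
\newcommand{\Cset}{\mathbb{C}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\ri}{\mathrm{i}}
\newcommand{\ve}{\varepsilon}
\newcommand{\wt}{\operatorname{wt}}

\begin{document}

\title[Common zeros of Legendre polynomials]{A proof of Stieltjes' conjecture on the common zeros of Legendre polynomials}
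\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A conjecture going back to Stieltjes asserts that two different Legendre polynomials have no common zero other than the origin. We prove this conjecture. The proof constructs an intertwiner between the associated Legendre operator and the free operator, and uses it over the $2$-adic numbers to recover the degree of a Legendre polynomial from two of its conjugate zeros. The same method shows that, for all but at most seven zeros of any Legendre polynomial, exactly one spherical harmonic, up to a constant factor, vanishes on the corresponding parallel.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The Legendre polynomials $P_n$ are the polynomial eigenfunctions of the Sturm--Liouville problem
\begin{equation}\label{eq:legendre}
\big((x^2-1)y'\big)'=n(n+1)\,y,
\end{equation}
normalized by $P_n(1)=1$. Their zeros are simple and lie in $(-1,1)$, and the zeros of consecutive polynomials interlace \cite{Sz}. Every polynomial of odd degree vanishes at the origin. This paper concerns the question of whether there are any other coincidences among the zeros.

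The question arises in several areas. The zeros of $P_n$ are the nodes of Gaussian quadrature, so a common zero is a node shared by two rules. They also give the nodal parallels of the zonal spherical harmonics, and in this form the question appears in the work of Bourgain and Rudnick on curves where many eigenfunctions vanish \cite{BR}. If non-zonal harmonics are allowed, one has to compare the zeros of $P_m$ with those of all the derivatives $P_n^{(k)}$. This is the problem of finding the harmonic functions that vanish on a circular cone, studied by Mangoubi and Weller Weiser \cite{MW}.

A further motivation comes from exceptional orthogonal polynomials. Garc\'ia-Ferrero, G\'omez-Ullate and Milson \cite{GGM} proved that exceptional operators have trivial monodromy at their primary poles and are Darboux connected to classical operators. For a chain of Darboux transformations these poles are the zeros of a Wronskian, and a common zero of two seed functions produces a multiple zero. Multiple zeros do occur for special values of the parameters \cite{GGM}. In the Hermite case they are conjectured to occur only at the origin \cite{FHV}.

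For other classical functions, common zeros have been excluded by arithmetic. Schur's irreducibility theorems deal with the Hermite polynomials \cite{Sc}, and Siegel's transcendence theorem deals with the Bessel functions of integer order \cite{Si}. The Legendre case goes back to a letter from Stieltjes to Hermite \cite{St}.

\begin{conj}[Stieltjes 1890]\label{conj}
If $m\neq n$, then $P_m$ and $P_n$ have no common zero other than $x=0$.
\end{conj}

The traditional approach is through the stronger conjecture, also due to Stieltjes, that $P_{2n}$ and $P_{2n+1}/x$ are irreducible over $\Qset$. This is known for special families of degrees by the work of Holt, Ille, Wahab and others \cite{Ho,Il,Wa}; see \cite{CH} for a survey. More recently, Mangoubi and Weller Kadets \cite{MK} bounded the number of Legendre polynomials that can vanish at a given non-zero point. To our knowledge, Conjecture \ref{conj} has remained open. Our main result settles it.

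\begin{thm}\label{thm:main}
Conjecture \ref{conj} is true.
\end{thm}

The proof also applies to derivatives, and hence to the associated Legendre functions.

\begin{thm}\label{thm:assoc}
Let $x_0\neq0$ be a zero of $P_m$, and suppose that $P_n^{(k)}(x_0)=0$, where $0\leq k\leq n$. Then
\begin{enumerate}
\item[(i)] $k$ is even;
\item[(ii)] if $x_0^2$ has degree at least $4$ over $\Qset$, then $n=m$ and $k=0$.
\end{enumerate}
The hypothesis in (ii) holds for at least $8\lfloor m/8\rfloor$ of the $m$ zeros of $P_m$.
\end{thm}

Some hypothesis is needed in (ii), because $P_2$ and $P_5''$ both vanish at $1/\sqrt3$.

Neither theorem relies on irreducibility over $\Qset$. In Section \ref{sec:prelim} we recall Wahab's factorization of $P_m$ over $\Qset_2$, which sorts the zeros into \emph{levels}. Zeros of the same level are conjugate, so a rational polynomial that vanishes at one of them vanishes at all of them.

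In Section \ref{sec:darboux} we regard $k^2$, rather than $n(n+1)$, as the spectral parameter. The associated Legendre operator then has trivial monodromy and is Darboux connected to the free operator. Here we obtain an intertwiner as an eigenvector of a commutator map on a finite-dimensional space of operators; a similar construction appears in \cite[Section 6]{GGM}. We work in a space of operators that preserve vanishing at a given point. The outcome is a finite formula for the solution that vanishes there.

In Section \ref{sec:struct} we evaluate this formula $2$-adically. It shows that a zero $x_0$ of level at least two has a conjugate zero close to $1/x_0$, whose position is tied to $n$ and $k$ by an explicit power series. In Section \ref{sec:proof} we show that this relation determines the parameters, we treat level one by a direct congruence, and we prove the two theorems. Section \ref{sec:appl} gives applications to exceptional operators and to nodal sets.

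\section{Preliminaries}\label{sec:prelim}

Let $\Cset_2$ be the completion of an algebraic closure of $\Qset_2$. Its valuation $v$ is normalized by $v(2)=1$, and we put $|a|=2^{-v(a)}$. We fix an embedding of $\overline{\Qset}$ in $\Cset_2$, and write $\ri$ for a square root of $-1$. The notation $a=O(b)$ means $v(a)\geq v(b)$, and a \emph{unit} is an element of valuation zero. If $\wt(l)$ denotes the number of ones in the binary expansion of $l$, then
\begin{equation}\label{eq:factorial}
v(l!)=l-\wt(l).
\end{equation}
We write $a^{\underline l}=a(a-1)\cdots(a-l+1)$.

A function on a disc in $\Cset_2$ is \emph{analytic} if it is the sum of a single power series that converges on the disc. We use the following standard facts; see \cite{Ro}.
\begin{enumerate}
\item[(A1)] On an open disc, derivatives and primitives of analytic functions are analytic, and so is the reciprocal of an analytic function without zeros. A composition of analytic maps between discs is analytic.
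\item[(A2)] If $f,g$ are analytic on a closed disc $\Delta$, and $|f-g|<\max_\Delta|g|$ at every point of $\Delta$, then $f$ and $g$ have the same number of zeros in $\Delta$.
\item[(A3)] The series $\log s$ is analytic on the disc $v(s-1)>0$, and takes products to sums. Since $v(\ri-1)=1/2$ and $\ri^4=1$, we have $\log\ri=0$.
\item[(A4)] A side of slope $c$ and horizontal length $d$ in the Newton polygon of a polynomial over $\Qset_2$ corresponds to a factor of degree $d$ over $\Qset_2$, whose roots are the roots of valuation $-c$.
\end{enumerate}

\begin{definition}
We say that $x\in\Cset_2$ has \emph{level} $j$, where $j\geq0$ is an integer, if
\[
v\Big(\frac{x-1}{2}\Big)=-2^{-j}.
\]
\end{definition}

The following result is due to Wahab \cite{Wa}. We include the short proof.

\begin{prop}\label{prop:wahab}
Let $m=2^{j_1}+\dots+2^{j_r}$, with $j_1>\dots>j_r\geq0$. For each $i$, the polynomial $P_m$ has exactly $2^{j_i}$ zeros of level $j_i$, and they are the roots of an irreducible polynomial over $\Qset_2$. There are no other zeros.
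\end{prop}

\begin{proof}
We have
\[
P_m(1+2t)=\sum_{l=0}^m c_lt^l,\qquad c_l=\frac{(m+l)!}{(m-l)!\,l!^2}.
\]
By \eqref{eq:factorial}, $v(c_l)=2\wt(l)+\wt(m-l)-\wt(m+l)$. Since $m+l=2l+(m-l)$, it follows that $v(c_l)\geq\wt(l)$, with equality when $2l$ and $m-l$ have no binary digit in common.

Put $m_0=0$ and $m_i=2^{j_1}+\dots+2^{j_i}$. Then $v(c_{m_i})=i$, while $v(c_l)\geq\wt(l)\geq i$ for $m_{i-1}<l\leq m_i$. Hence the Newton polygon has vertices $(m_i,i)$, and its $i$th side has length $2^{j_i}$ and slope $2^{-j_i}$. The corresponding factor is irreducible, because an element of valuation $-2^{-j_i}$ has degree at least $2^{j_i}$ over $\Qset_2$.
\end{proof}

\begin{remark}\label{rem:low}
The origin has level $0$, so every non-zero zero of $P_m$ has level at least $1$. The reflection $x\mapsto-x$ sends $t=(x-1)/2$ to $-1-t$, and therefore preserves levels. In particular, if $x_0$ is a zero of level $1$, then the zeros of that level are $\pm x_0$. In this case $x_0^2\in\Qset_2$ and $v(x_0^2-1)=1$.
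\end{remark}

\section{Darboux transformations and the intertwiner}\label{sec:darboux}

In this section and the next we fix a point $x_0$ of level $j\geq2$, and we set
\[
\ve=2^{-j}\leq\frac14,\qquad q_0=\frac{x_0-1}{x_0+1}.
\]
Then $q_0$ is a unit and $v(1-q_0)=\ve$. Let $\Omega$ be the open disc $v(s-1)>1/4$, which contains both $1$ and $\ri$, and let $\cO$ be the ring of analytic functions on $\Omega$. Define
\begin{gather*}
q=q_0s^2,\qquad x=\frac{1+q}{1-q},\qquad p=x^2-1=\frac{4q}{(1-q)^2},\\
\rho=\frac{2q_0s}{(1-q_0)(1-q)},\qquad \gamma=\frac{s+s^{-1}}2,\qquad \beta=\frac{s-s^{-1}}2 .
\end{gather*}
On $\Omega$ we have $v(s^2-1)>1/2$, and hence $v(1-q)=\ve$. Thus all these functions belong to $\cO$. Moreover, $x(1)=x_0$, and
\begin{equation}\label{eq:sizes}
x(s)\text{ has level }j,\qquad v(\rho(s))=1-2\ve,\qquad\text{for all } s\in\Omega .
\end{equation}
With $D=s\,d/ds$, differentiation gives
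\[
Dx=p,\qquad D\rho=x\rho,\qquad D\gamma=\beta,\qquad D\beta=\gamma,
\]
and consequently
\begin{equation}\label{eq:D2rho}
D^2\rho^l=\big(l^2+l(l+1)p\big)\rho^l .
\end{equation}
We also have $x\beta+\gamma=s(1-q_0)/(1-q)$, so that
\begin{equation}\label{eq:key}
2\rho\,(x\beta+\gamma)=p .
\end{equation}

\begin{definition}
The \emph{associated Legendre operator} of degree $n$ is $T_n=D^2-n(n+1)p$.
\end{definition}

\begin{prop}\label{prop:eigen}
The function $y=\rho^kP_n^{(k)}(x)\in\cO$ satisfies $T_n[y]=k^2y$.
\end{prop}

\begin{proof}
Differentiating \eqref{eq:legendre} $k$ times shows that $w=P_n^{(k)}$ satisfies
\[
pw''+2(k+1)xw'=\big(n(n+1)-k(k+1)\big)w .
\]
By \eqref{eq:D2rho},
\[
D^2y=\rho^k\Big(\big(k^2+k(k+1)p\big)w+p\,\big(pw''+2(k+1)xw'\big)\Big)=\big(k^2+n(n+1)p\big)y.\qedhere
\]
\end{proof}

\begin{remark}
Over the complex numbers, $T_n$ is the P\"oschl--Teller operator in the variable $\log s$. Its poles have trivial monodromy in the sense of \cite{DG,GGM}, and the factorizations
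\[
T_n=(D+nx)(D-nx)+n^2,\qquad T_{n-1}=(D-nx)(D+nx)+n^2
\]
connect it to $T_0=D^2$. The differential intertwiner given by this chain does not preserve the condition $y(1)=0$. We therefore look for an intertwiner in a different space of operators.
\end{remark}

For $f\in\cO$, let $J[f]\in\cO$ be defined by
\[
D\,J[f]=\beta f,\qquad J[f](1)=0 .
\]
Let $\cO_1\subset\cO$ be the subspace of functions that vanish at $s=1$. The operators $L_l=\rho^lJ^l$, $l\geq0$, preserve $\cO_1$. They are linearly independent, because $L_l$ raises the order of vanishing at $s=1$ by exactly $2l$. Let $\cL_n$ be the span of $L_0,\dots,L_n$.

\begin{lem}\label{lem:commute}
Let $f\in\cO_1$ and $f_l=J^l[f]$. Then
\begin{equation}\label{eq:commute}
D^2f_l=J^l[D^2f]+2l\gamma f_{l-1}-l^2f_l,\qquad l\geq0,
\end{equation}
where the middle term is absent for $l=0$.
\end{lem}

\begin{proof}
Let $E_l$ be the left side minus the right side, so that $E_0=0$. For $l\geq1$ we have $D^2f_l=\gamma f_{l-1}+\beta Df_{l-1}$, and so
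\[
E_l=\beta Df_{l-1}-(2l-1)\gamma f_{l-1}+l^2f_l-J^l[D^2f].
\]
This vanishes at $s=1$. Moreover,
\[
DE_l=\beta\Big(D^2f_{l-1}-J^{l-1}[D^2f]+(l-1)^2f_{l-1}\Big)-2(l-1)\gamma Df_{l-1}=\beta E_{l-1}.
\]
The result follows by induction.
\end{proof}

\begin{lem}\label{lem:cA}
Let $\cA:\cL_n\to\cL_n$ be the linear map given by $\cA(L_l)=l(l+1)L_l+lL_{l-1}$. Then, on $\cO_1$,
\[
D^2L-LD^2=p\,\cA(L),\qquad L\in\cL_n .
\]
\end{lem}

\begin{proof}
By \eqref{eq:D2rho} and \eqref{eq:commute},
\begin{align*}
D^2(\rho^lf_l)&=\rho^l\Big(\big(l^2+l(l+1)p\big)f_l+2lx\beta f_{l-1}+D^2f_l\Big)\\
&=\rho^lJ^l[D^2f]+l(l+1)p\,\rho^lf_l+2l\rho^l(x\beta+\gamma)f_{l-1}.
\end{align*}
By \eqref{eq:key}, the last term equals $lp\,\rho^{l-1}f_{l-1}$.
\end{proof}

The solution of $D^2S=k^2S$ with $S(1)=0$ and $DS(1)=1$ is
\[
S_0=\frac{s^k-s^{-k}}{2k}\quad(k\geq1),\qquad S_0=\log s\quad(k=0).
\]
We put $S_l=J^l[S_0]$, leaving the dependence on $k$ implicit. The main result of this section is the following.

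\begin{thm}\label{thm:inter}
Let $0\leq k\leq n$ and $\mu=n(n+1)/2$, and set
\begin{equation}\label{eq:Y}
Y_{n,k}=\sum_{l=0}^nC_l\,\rho^lS_l,\qquad C_l=\frac{2^l}{l!}\prod_{a=0}^{l-1}\Big(\mu-\frac{a(a+1)}2\Big).
\end{equation}
If $P_n^{(k)}(x_0)=0$, then $\rho^kP_n^{(k)}(x)$ is a non-zero constant multiple of $Y_{n,k}$ on $\Omega$.
\end{thm}

\begin{proof}
The coefficients satisfy
\[
(l+1)C_{l+1}=\big(n(n+1)-l(l+1)\big)C_l,\qquad C_{n+1}=0 .
\]
This says that $L=\sum_lC_lL_l$ is an eigenvector of $\cA$ with eigenvalue $n(n+1)$. By Lemma \ref{lem:cA}, we have $T_nL=LD^2$ on $\cO_1$. Hence $Y_{n,k}=L[S_0]$ satisfies
\[
T_n[Y_{n,k}]=k^2Y_{n,k},\qquad Y_{n,k}(1)=0,\qquad DY_{n,k}(1)=1 .
\]
Since $s=1$ is an ordinary point, the power series solutions that vanish there form a one-dimensional space. By Proposition \ref{prop:eigen}, $\rho^kP_n^{(k)}(x)$ is a non-zero element of this space.
\end{proof}

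\begin{remark}
Over the real numbers, \eqref{eq:Y} is an expanded form of the classical transmutation formula, whose kernel is a Riemann function expressed by $P_n$; see \cite{Co}. The advantage of working in $\Cset_2$ is that the formula can be evaluated near $s=\ri$, where the logarithm vanishes.
\end{remark}

\section{The structure theorem for conjugate zeros}\label{sec:struct}

Near $s=\ri$ we use $\gamma$ as a coordinate. The binomial series
\[
s=\gamma+\ri\sqrt{1-\gamma^2}
\]
is analytic on the disc $v(\gamma)>1$, where it satisfies $v(s-\ri)>1$. In particular, it takes values in $\Omega$. By means of this substitution we regard the elements of $\cO$ as analytic functions of $\gamma$. On this disc $\beta$ is a unit, $\beta^2=\gamma^2-1$, and $D=\beta\,d/d\gamma$. Let $\Delta$ be the smaller closed disc
\[
\Delta=\{\gamma: v(\gamma)\geq2-2\ve\}.
\]
The main result of this section is the following.

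\begin{thm}\label{thm:twin}
Suppose that $x_0$ is a zero of $P_m$ of level $j\geq2$. Then there is a point $\gamma_1\in\Delta$ such that $Y_{n,k}(\gamma_1)=0$ for every pair $0\leq k\leq n$ with $P_n^{(k)}(x_0)=0$.
\end{thm}

The proof requires the expansion of $Y_{n,k}$ on $\Delta$. For $l<0$, define $S_l$ to be the derivative of order $-l$ of $S_0$ with respect to $\gamma$. Then $dS_l/d\gamma=S_{l-1}$ for all $l\in\Zset$. If $\sigma_l$ denotes the value of $S_l$ at $\gamma=0$, Taylor's formula reads
\begin{equation}\label{eq:taylor}
S_l=\sum_{r\geq0}\sigma_{l-r}\frac{\gamma^r}{r!}.
\end{equation}

\begin{lem}\label{lem:sigma}
For all $l\in\Zset$ we have
\begin{equation}\label{eq:sigma}
\sigma_{l-2}=(l^2-k^2)\,\sigma_l .
\end{equation}
If $l-k$ is even, then $\sigma_l=0$. If $l-k$ is odd, then $\sigma_l$ is a unit.
\end{lem}

\begin{proof}
We have $D^2S_l=(\gamma^2-1)S_{l-2}+\gamma S_{l-1}$. Hence \eqref{eq:commute}, with $f=S_0$, gives
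\[
(\gamma^2-1)S_{l-2}-(2l-1)\gamma S_{l-1}+(l^2-k^2)S_l=0,\qquad l\geq0 .
\]
The derivative of this relation with respect to $\gamma$ is the same relation with $l-1$ in place of $l$. It therefore holds for all $l\in\Zset$, and setting $\gamma=0$ gives \eqref{eq:sigma}.

For $l\geq0$, the formula for a repeated integral gives
\[
S_l(s)=\frac1{l!}\int_1^s\big(\gamma(s)-\gamma(u)\big)^l\,\frac{u^k+u^{-k}}2\,\frac{du}u .
\]
Here the power is expanded by the binomial theorem, and each integral denotes the primitive in $\cO$ that vanishes at $1$. Take $s=\ri$, so that $\gamma(s)=0$. If $l-k$ is even, the integrand is a linear combination of the forms $(u^b+u^{-b})\,du/u$ with $b$ even. Their primitives are $(u^b-u^{-b})/b$ for $b\neq0$ and $2\log u$ for $b=0$. All of these vanish at $u=1$ and at $u=\ri$, by (A3). Hence $\sigma_l=0$, and \eqref{eq:sigma} extends this to negative $l$.

If $k$ is odd, then $\sigma_0=\ri^k/k$. If $k$ is even, then $\sigma_{-1}=DS_0(\ri)/\beta(\ri)=\ri^{k-1}$. Both are units. Since $l^2-k^2$ is odd when $l-k$ is odd, the last assertion follows from \eqref{eq:sigma}.
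\end{proof}

We next introduce the series that describes the case of even $k$. Let $K$ be an indeterminate, and let $\cR$ be the ring obtained from $\Zset_2[K]$ by inverting $b^2-K$ for all odd $b$. For $c\in\cR$ and $K\in2\Zset_2$ we have
\begin{equation}\label{eq:lip}
c(K)\in\Zset_2,\qquad c(K)-c(0)\in K\Zset_2 .
\end{equation}
For odd $l\in\Zset$, define $\omega_l\in\cR$ by $\omega_{-1}=1$ and $\omega_{l-2}=(l^2-K)\omega_l$.

\begin{definition}
For $N\geq1$, let
\begin{equation}\label{eq:QN}
Q_N(h,M;K)=\sum_{l+r=2N+1}\frac{2^{2N-1}}{l!\,r!}\;\omega_{l-r}\,h^r\prod_{a=0}^{l-1}\Big(M(1-K)-\frac{a(a+1)}2\Big),
\end{equation}
where the sum is over $l,r\geq0$. We set
\[
\Phi(h,\tau;M,K)=h+M+2\sum_{N\geq1}Q_N(h,M;K)\,\tau^N .
\]
\end{definition}

\begin{lem}\label{lem:QN}
Each $Q_N$ is a polynomial in $h$ and $M$, with coefficients in $\cR$ and without constant term. Moreover,
\begin{equation}\label{eq:Q1}
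Q_1(-M,M;K)=\frac{M(8M+1)}3\Big(\frac{8M+3}{9-K}-M\Big).
\end{equation}
\end{lem}

\begin{proof}
The number $l!\,r!$ divides $(2N+1)!$, whose valuation is $2N-\wt(N)\leq2N-1$. Hence the numerical factors in \eqref{eq:QN} lie in $\Zset_2$. A term with $r\geq1$ is divisible by $h$, and a term with $l\geq1$ is divisible by $M$.

With $\mu=M(1-K)$, we have
\[
Q_1=\frac{(1-K)h^3}3+\mu h^2+\frac{\mu(\mu-1)h}{1-K}+\frac{\mu(\mu-1)(\mu-3)}{3(1-K)(9-K)} .
\]
At $h=-M$ this becomes
\[
M^2-\frac{\mu M^2}3+\frac{M(\mu-1)(\mu-3)}{3(9-K)} .
\]
Substituting $\mu=M(9-K)-8M$ gives \eqref{eq:Q1}.
\end{proof}

In particular, $\Phi$ converges whenever $v(h)\geq0$, $v(\tau)>0$, $M\in\Zset_2$ and $K\in2\Zset_2$. By \eqref{eq:sizes}, the functions
\begin{equation}\label{eq:htau}
h=\frac{\gamma}{2\rho},\qquad\tau=\rho^2
\end{equation}
satisfy $v(h)\geq0$ and $v(\tau)=2-4\ve\geq1$ on $\Delta$. They do not depend on $n$ or $k$.

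\begin{prop}\label{prop:expansion}
If $k$ is odd, then $Y_{n,k}$ has no zero in $\Delta$. If $k$ is even, then on $\Delta$
\begin{equation}\label{eq:expansion}
Y_{n,k}=2\rho\,\sigma_{-1}\,\Phi(h,\tau;M,K),\qquad M=\frac{n(n+1)}{2(1-k^2)},\qquad K=k^2 .
\end{equation}
\end{prop}

\begin{proof}
Substitute \eqref{eq:taylor} into \eqref{eq:Y}, and put $\gamma=2h\rho$. Since $C_l=0$ for $l>n$, we obtain
\[
Y_{n,k}=\sum_{l,r\geq0}\frac{2^{l+r}}{l!\,r!}\;\rho^{l+r}\,\sigma_{l-r}\,h^r\prod_{a=0}^{l-1}\Big(\mu-\frac{a(a+1)}2\Big).
\]
The term with indices $l,r$ is $O(\rho^{l+r})$, and $v(\rho)>0$. If $k$ is odd, the term with $l=r=0$ is the unit $\sigma_0$, so that $Y_{n,k}$ is a unit. If $k$ is even, then by Lemma \ref{lem:sigma} only odd values of $l+r$ occur, and $\sigma_{l-r}=\sigma_{-1}\,\omega_{l-r}(k^2)$. Collecting the terms with $l+r=2N+1$, and using $\mu=M(1-K)$, gives \eqref{eq:expansion}.
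\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:twin}]
We first show that $Y_{m,0}$ has a zero in $\Delta$. Let $\rho_*$ be the value of $\rho$ at $s=\ri$. Then
\[
\frac{\rho}{\rho_*}=\frac s\ri\,\Big(1-\frac{q_0(s^2+1)}{1+q_0}\Big)^{-1}.
\]
On $\Delta$ we have $v(s-\ri)>1$ and $v(s^2+1)>2$, while $v(1+q_0)=\ve$. Hence $\rho=\rho_*+O(2\rho_*)$. With $M_0=m(m+1)/2$, Proposition \ref{prop:expansion} gives
\[
\frac{Y_{m,0}}{\sigma_{-1}}=2\rho\,\big(h+M_0+O(2\tau)\big)=\gamma+2M_0\rho_*+O(4\rho_*).
\]
The radius of $\Delta$ is $|2\rho_*|$. The linear function $\gamma+2M_0\rho_*$ therefore has a zero in $\Delta$, and its maximum modulus there is $|2\rho_*|$. By (A2), $Y_{m,0}$ has a zero $\gamma_1\in\Delta$.

Let $x_1$ be the value of $x$ at $\gamma_1$. By Theorem \ref{thm:inter} we have $P_m(x_1)=0$, and by \eqref{eq:sizes} the point $x_1$ has level $j$. Proposition \ref{prop:wahab} shows that $x_0$ and $x_1$ are conjugate over $\Qset_2$.

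Now suppose that $P_n^{(k)}(x_0)=0$. This polynomial has rational coefficients, so $P_n^{(k)}(x_1)=0$ as well. A second application of Theorem \ref{thm:inter} gives $Y_{n,k}(\gamma_1)=0$.
\end{proof}

\begin{example}
In terms of the two zeros $x_0,x_1$, the values of \eqref{eq:htau} at $\gamma_1$ are
\[
h=\frac{x_0x_1-1}{(x_0^2-1)(x_1^2-1)},\qquad\tau=\frac{(x_0^2-1)(x_1^2-1)}4 .
\]
For $P_4=(35x^4-30x^2+3)/8$, all the zeros have level $2$. Here $\tau=2/35$, and $x_0x_1$ is the square root of $3/35$ in $1+8\Zset_2$. Thus
\[
h=\frac{35}8\Big(\sqrt{1-\tfrac{32}{35}}-1\Big)\equiv14\pmod{32}.
\]
On the other hand, $M=10$, and the first two terms of the solution of $\Phi=0$ are
\[
-M-2\tau\,Q_1(-M,M;0)=-10+24=14 .
\]
\end{example}

\section{Proof of the Conjecture}\label{sec:proof}

Two preliminary results remain. The first compares two solutions of the equation $\Phi=0$.

\begin{prop}\label{prop:rigid}
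Let $v(h)\geq0$ and $v(\tau)>0$. Suppose that $M,M_0\in\Zset_2$ and $K\in2\Zset_2$ satisfy
\[
\Phi(h,\tau;M,K)=\Phi(h,\tau;M_0,0)=0 .
\]
Then
\begin{equation}\label{eq:rigid}
v(M-M_0)=v(2MK\tau),
\end{equation}
where both sides may be infinite.
\end{prop}

\begin{proof}
We omit the arguments $h,\tau$ of $\Phi$. Since the $Q_N$ have no constant term, the equation $\Phi(M,K)=0$ has the form $h\,(1+O(2\tau))+M\,(1+O(2\tau))=0$. Hence
\begin{equation}\label{eq:hM}
h=-M+O(2M\tau).
\end{equation}
Since the $Q_N$ are polynomials with integral coefficients,
\begin{equation}\label{eq:varM}
\Phi(M,0)-\Phi(M_0,0)=(M-M_0)\big(1+O(2\tau)\big).
\end{equation}

By \eqref{eq:lip} and Lemma \ref{lem:QN}, for the given value of $K$ we can write
\[
Q_N(h,M;K)-Q_N(h,M;0)=K\,\tilde Q_N(h,M),
\]
where $\tilde Q_N$ is a polynomial over $\Zset_2$ without constant term. By \eqref{eq:hM},
\[
\tilde Q_N(h,M)=O(M),\qquad\tilde Q_1(h,M)=\tilde Q_1(-M,M)+O(2M\tau).
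\]
Together with \eqref{eq:Q1}, this gives
\begin{equation}\label{eq:varK}
\Phi(M,K)-\Phi(M,0)=2MK\tau\left(\frac{(8M+1)(8M+3)}{27\,(9-K)}+O(\tau)\right).
\end{equation}
The last factors in \eqref{eq:varM} and \eqref{eq:varK} are units. The two left sides add up to zero, and \eqref{eq:rigid} follows.
\end{proof}

At level $1$ the quantity $\tau$ would be a unit, and the above argument does not apply. We use instead a congruence in the degree. A Hensel-type analysis of this kind was carried out in \cite{MW} for the point $1/\sqrt3$.

\begin{prop}\label{prop:level1}
Let $x_0$ be a zero of $P_m$ of level $1$, and suppose that $P_n^{(k)}(x_0)=0$, where $0\leq k\leq n$. Then $k$ is even. If $k=0$, then $n=m$.
\end{prop}

\begin{proof}
Write $n-k=2d+e$, with $e\in\{0,1\}$. Up to a non-zero constant, the Gegenbauer polynomial $P_n^{(k)}$ equals
\[
x^{n-k}\,{}_2F_1\big(-d,\tfrac12-d-e;\tfrac12-n;x^{-2}\big);
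\]
see \cite[Section 4.7]{Sz}. By Pfaff's transformation, this is
\[
x^e(x^2-1)^d\,{}_2F_1\Big(-d,-d-k;\tfrac12-n;\frac1{1-x^2}\Big).
\]
Put $R=2/(1-x_0^2)$, which is a unit of $\Zset_2$ by Remark \ref{rem:low}. The equation $P_n^{(k)}(x_0)=0$ becomes
\begin{equation}\label{eq:Psi}
\Psi:=\sum_{r\geq0}\frac{d^{\underline r}\,(d+k)^{\underline r}}{r!\,\delta_r}(-R)^r=0,\qquad\delta_r=\prod_{b=0}^{r-1}(2n-1-2b).
\end{equation}
The numbers $\delta_r$ are odd, and the term of index $r$ is divisible by $r!$. Hence
\[
\Psi\equiv1+d(d+k)\pmod2 .
\]
It follows that $d$ is odd and $k$ is even.

Now let $k=0$. We show that $R$ determines $n$. Since \eqref{eq:Psi} holds for $m$ as well, this will complete the proof. Write $d=2a+1$, so that $2n-1=8a+3+2e$. Grouping the terms $r=2l$ and $r=2l+1$, we obtain the finite sum
\[
\Psi=\sum_{l\geq0}A_l\,u_l\,w_l,
\]
where
\[
A_l=\frac{2^l(a^{\underline l})^2}{l!},\qquad
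u_l=\frac{R^{2l}\prod_{b=0}^{l-1}(d-2b)^2}{(2l-1)!!\;\delta_{2l}},\qquad
w_l=1-\frac{R\,(d-2l)^2}{(2l+1)(2n-1-4l)} .
\]
Here $A_l$ is divisible by $2^l$, $u_l$ is a unit, $w_l$ is even, and $A_0=u_0=1$. Thus $\Psi=0$ implies $w_0\equiv0\pmod4$, that is,
\[
R\equiv2n-1\equiv3+2e\pmod4 .
\]
Hence $R$ determines $e$. This congruence also gives $w_1\equiv2\pmod4$.

With $R$ and $e$ fixed, regard the above quantities as functions of the integer $a\geq0$. Suppose that $\Psi$ vanishes at two different values $a,a'$, and write
\[
[f]=\frac{f(a)-f(a')}{a-a'},\qquad\text{so that}\qquad[fg]=[f]\,g(a)+f(a')\,[g].
\]
The odd numbers
\[
(d-2b)^2=1+4(a-b)(a-b+1),\qquad2n-1-2b=8a+3+2e-2b
\]
have divided differences divisible by $4$ and by $8$, respectively. Hence $[u_lw_l]\equiv0\pmod4$ for all $l$, and
\[
[w_0]\equiv[d^2]=4(a+a'+1)\pmod8 .
\]
Since $A_1=2a^2$ and $u_1w_1\equiv2\pmod4$, we have
\[
[A_1u_1w_1]\equiv4(a+a')\pmod8 .
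\]
For $l\geq2$, both $A_l$ and
\[
[A_l]=2^l\,[a^{\underline l}]\left(\binom al+\binom{a'}l\right)
\]
are divisible by $4$. As $u_lw_l$ is even, it follows that $[A_lu_lw_l]\equiv0\pmod8$. Adding these congruences gives $[\Psi]\equiv4\pmod8$, whereas $[\Psi]=0$. This contradiction shows that $R$ determines $a$, and hence $n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $x_0\neq0$ be a common zero of $P_m$ and $P_n$, and let $j\geq1$ be its level. If $j=1$, then $n=m$ by Proposition \ref{prop:level1}.

Let $j\geq2$, and let $h,\tau$ be the values of \eqref{eq:htau} at the point $\gamma_1$ of Theorem \ref{thm:twin}. By Proposition \ref{prop:expansion},
\[
\Phi\big(h,\tau;\tfrac12n(n+1),0\big)=\Phi\big(h,\tau;\tfrac12m(m+1),0\big)=0 .
\]
Proposition \ref{prop:rigid}, with $K=0$, gives $n(n+1)=m(m+1)$. Therefore $n=m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:assoc}]
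If $x_0$ has level $1$, assertion (i) is contained in Proposition \ref{prop:level1}. Otherwise it follows from Theorem \ref{thm:twin} and the first part of Proposition \ref{prop:expansion}.

We now prove (ii). Every conjugate of $x_0$ over $\Qset$ is a non-zero common zero of $P_m$ and $P_n^{(k)}$, and these conjugates have at least four different squares. By Proposition \ref{prop:wahab} and Remark \ref{rem:low}, the zeros of $P_m$ of levels $1$ and $2$ have at most three different squares. After replacing $x_0$ by a conjugate, we may therefore assume that it has level $j\geq3$.

Since $k$ is even, Theorem \ref{thm:twin} and Proposition \ref{prop:expansion} show that the hypotheses of Proposition \ref{prop:rigid} hold, with
\[
M=\frac{n(n+1)}{2(1-k^2)},\qquad M_0=\frac{m(m+1)}2,\qquad K=k^2 .
\]
Note that $M\neq0$, because $P_0$ has no zeros. If $k\neq0$, then the right side of \eqref{eq:rigid} is finite. It is not an integer, because $v(\tau)=2-2^{2-j}$ and $j\geq3$. But the left side is an integer or infinite. Hence $k=0$, and then $n=m$ by Theorem \ref{thm:main}.

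Finally, by Proposition \ref{prop:wahab}, exactly $8\lfloor m/8\rfloor$ zeros of $P_m$ have level at least $3$. Each of them has degree at least $8$ over $\Qset_2$, so its square has degree at least $4$ over $\Qset$.
\end{proof}

\section{Exceptional operators and nodal sets}\label{sec:appl}

We now return to the questions described in the Introduction. The two-step Darboux transformation of the Legendre operator with seed functions $P_m,P_n$ has its primary poles at the zeros of their Wronskian. The following is the Legendre analogue, for two seed functions, of the conjecture in \cite{FHV}.

\begin{cor}
If $m\neq n$, then every zero of $\eta=P_mP_n'-P_m'P_n$ in $\Cset\setminus\{0\}$ is simple.
\end{cor}

\begin{proof}
By \eqref{eq:legendre},
\[
\big((x^2-1)\eta\big)'=\big(n(n+1)-m(m+1)\big)P_mP_n .
\]
At a multiple zero $x_0$ of $\eta$, one of the two polynomials must therefore vanish, say $P_m$. Since $P_m'(x_0)\neq0$, the equation $\eta(x_0)=0$ gives $P_n(x_0)=0$. By Theorem \ref{thm:main}, $x_0=0$.
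\end{proof}

The interior nodes of the Lobatto quadrature rules are the zeros of the polynomials $P_n'$. Theorems \ref{thm:main} and \ref{thm:assoc}(i) therefore have the following consequence.

\begin{cor}
A non-zero node of a Gauss--Legendre rule is not a node of any other Gauss--Legendre rule, nor of any Lobatto rule.
\end{cor}

Our last application determines all the harmonic functions that vanish on certain circular cones.

\begin{cor}\label{cor:cone}
Let $x_0$ be a zero of $P_m$ such that $x_0^2$ has degree at least $4$ over $\Qset$; for example, any zero of $P_m$ when $8$ divides $m$. Let
\[
\mathcal C=\{\xi\in\Rset^3:\xi_3=x_0\|\xi\|\}.
\]
If a function is harmonic in a ball centred at the origin and vanishes on the part of $\mathcal C$ in that ball, then it is a constant multiple of $\|\xi\|^mP_m(\xi_3/\|\xi\|)$. In particular, up to a constant factor, exactly one eigenfunction of the Laplacian on $S^2$ vanishes on the parallel $\cos\theta=x_0$.
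\end{cor}

\begin{proof}
Since $\mathcal C$ is a cone, each homogeneous term in the Taylor series of the function vanishes on $\mathcal C$. The term of degree $n$ is harmonic, so its restriction to the unit sphere has the form
\[
\sum_{|k|\leq n}c_k\,(\sin\theta)^{|k|}\,P_n^{(|k|)}(\cos\theta)\,e^{\ri k\phi}.
\]
Since $|x_0|<1$, it vanishes on the parallel only if $c_kP_n^{(|k|)}(x_0)=0$ for every $k$. By Theorem \ref{thm:assoc}(ii), this forces $c_k=0$ unless $n=m$ and $k=0$.
\end{proof}

\begin{remark}
Corollary \ref{cor:cone} does not cover the cone $x_0^2=1/3$ considered in \cite{MW}. That point has level $1$, and our results do not decide whether it is a zero of infinitely many $P_n^{(k)}$ with $k$ even. Nor do they prove the irreducibility conjecture of Stieltjes. If that conjecture holds, then Theorem \ref{thm:assoc}(ii) applies to every non-zero zero of $P_m$ with $m\geq8$.
\end{remark}

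\end{document}
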